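\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\theoremstyle{definition}\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}\newtheorem{thm}[defn]{Theorem}\newtheorem*{mthm}{Main Theorem}
\newtheorem{lem}[defn]{Lemma}\newtheorem{prop}[defn]{Proposition}\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}\newtheorem{rmk}[defn]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{{\overline{\mathbb Q}}}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\sV}{\mathscr V}\newcommand{\sW}{\mathscr W}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\cores}{cores}\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\Wh}{Wh}
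\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\Fil}{Fil}

\begin{document}
\title{Euler systems for $\SO(n,2)\times\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq3$ we attach a tame Euler system to a holomorphic cusp form on $\SO(n,2)$ and an ordinary newform, and we prove an explicit reciprocity law which shows that it is non-zero in suitable weights. The form on $\SO(n,2)$ need not be ordinary. Under hypotheses on the Galois representations, we deduce cases of the Bloch--Kato conjecture in ranks zero and one. In rank one the Selmer group is spanned by an extension of geometric origin.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Earlier work on Euler systems}
Pushing forward Siegel units gives Euler systems for several groups of small rank. Hsu, Jin and Sakamoto \cite{HJS} did this for $\GSp_4\times\GL_2$, using the multiplicity one method of \cite{LSZ} for the norm relations. They left open whether their classes are non-zero. Loeffler and Zerbes \cite{LZ} then proved a reciprocity law for them in ordinary families, and deduced cases of the Bloch--Kato conjecture.

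Since $\mathrm{PGSp}_4=\SO(3,2)$, one may ask for a similar theory for $\SO(n,2)\times\GL_2$. The Rankin--Selberg integral exists for all $n$ \cite{GPSR}. However, it involves an Eisenstein series induced from a cusp form, and no analogue of Siegel units is known for such a series.

Sangiovanni Vincentelli and Skinner, developing an idea of Sharifi, work directly with \'etale classes of Eisenstein series and pull them back to a divisor. They treat the adjoint of a modular form using $\SO(2,2)\subset\SO(3,2)$, and have announced results for unitary groups. See \cite{Sha,BS,HKM} for accounts of this, and \cite{HKM} for announced work of Trejos Su\'arez on diagonal classes. We adopt this point of view for $\SO(n,2)\subset\SO(n+1,2)$.

\subsection{Outline of the results and the proofs}
Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$, with $n\geq3$. Let $Y$ be the Shimura variety of $H=\SO(V)$. Let $\pi$ be a cuspidal representation of $H(\A)$ generated by a holomorphic form of scalar weight $k\geq2n+2$. It contributes to $H^n(Y_\Qb,\sW)$, where $\sW$ has highest weight $(k-n,0,\dots,0)$.

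We assume throughout that $\pi$ is \emph{of general type}. By this we mean that its Hecke eigenvalues, outside any finite set of primes, occur neither in $H^i(Y_\Qb,\sW)$ for $i\neq n$ nor in the boundary cohomology. For $\GSp_4$ this excludes only CAP forms. The $\pi$-eigenspace $V_\pi\subset H^n(Y_\Qb,\sW)$ at a given level is then pure of weight $n$.

For a newform $f$ of weight $k'$, let $V_f$ be its cohomological Galois representation, and put
\[W=V_\pi\otimes V_f(k').\]
Let $\alpha_i$ and $\beta_j$ be the unitarily normalized Satake eigenvalues of $f$ and $\pi$ at $\ell$, and set
\[P_\ell(X)=\prod_{i,j}\bigl(1-\ell^{(n-k'-1)/2}\alpha_i\beta_jX\bigr).\]
Write $\Q(M)$ for the maximal $p$-extension of $\Q$ in $\Q(\mu_M)$, and $\Fr_\ell$ for arithmetic Frobenius. The classes are indexed by products of primes in an explicit set $\cP$ (Definition \ref{def:P}), from which we may remove finitely many elements.

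\begin{mthm}
There is a finite set $\Sigma$ of primes, depending only on $\pi$, with the following property. Let $p\notin\Sigma$. Let $f$ be a newform of weight $k'\geq k$ and level prime to $p$, ordinary at $p$. Then, at a suitable level, there are a stable lattice $T\subset W$ and classes $c_M\in H^1(\Q(M),T)$, for square-free products $M$ of primes in $\cP$, satisfying the following.
\begin{enumerate}
\item $\cores^{\Q(M\ell)}_{\Q(M)}c_{M\ell}=P_\ell(\Fr_\ell)\,c_M$.
\item If $k'>k$, the classes come from the relative \'etale cohomology of algebraic varieties, and are de Rham at $p$.
\item If $k'=k$, then $\exp^*(c_1)\neq0$.
\item Let $f_0$ be such a newform of weight $k$. If $k'>k$ is close enough to $k$ in weight space and $f$ is the member of weight $k'$ of the Hida family of $f_0$, then $c_1\neq0$.
\end{enumerate}
\end{mthm}

No ordinarity is required of $\pi$. The Euler factor in (1) is congruent modulo $\ell-1$ to a unit multiple of the one in \cite{Rub}, so \cite[Lemma 9.6.1]{Rub} converts one normalization into the other.

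\begin{cor}\label{cor:BK}
Assume hypotheses (a)--(d) of Section \ref{sec:Sel}. In particular $V_\pi$ is a sum of copies of the expected representation $\rho$, and the Galois image is large. Put $W_0=\rho\otimes V_f(k')$.
\begin{itemize}
\item In case (3), $H^1_f(\Q,W_0)=H^1_f(\Q,W_0^\vee(1))=0$.
\item In case (4), $H^1_f(\Q,W_0^\vee(1))=0$, and $H^1_f(\Q,W_0)$ is a line spanned by an extension of geometric origin.
\end{itemize}
\end{cor}

These are the ranks predicted by Bloch and Kato. In case (3), $L(W_0,0)$ is the last critical value and is non-zero. In case (4), a Gamma factor predicts a simple zero of $L(W_0^\vee(1),z)$ at $z=0$. The dimension of $W_0$ is $2n+2$ or $2n+4$. For $n=3$ our weights are disjoint from those of \cite{HJS}, which satisfy $k'\leq k-1$. Case (3) then lies in region (D) of \cite{LR}, whereas \cite{LZ} treats region (F).

The results have three limitations. We construct no classes over $\Q(\mu_{p^\infty})$. We treat one Tate twist for each $f$, and it is not the central one. Finally, $\cP$ is empty if $f$ has trivial character; Remark \ref{rmk:hyp} gives cases where it has positive density.

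\subsubsection*{Construction of the classes}
The variety $Y$ is a divisor in a Shimura variety $X$ for $\SO(n+1,2)$. Klingen Eisenstein series give classes in $H^{n+1}(X,\sV\otimes V_f(k'))$ for a local system $\sV$. As $f$ is ordinary, they lift to classes with coefficients in measures. We restrict these to $Y$ and integrate a rational function, which is a polynomial exactly when $k'>k$. For related uses of measures see \cite{LRZ}.

\subsubsection*{Norm relations}
The class $c_M$ involves the Eisenstein series of all twists $f\otimes\chi$. The main difficulty is to bound their denominators independently of $M$. We take the primes in $\cP$ to be Taylor--Wiles primes for $X$, so that one complex of finite rank computes the relevant cohomology for all $M$. The Cayley--Hamilton theorem then gives a uniform Eisenstein projector. The Euler factor comes from multiplicity one, as in \cite{LSZ,HJS}.

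\subsubsection*{Non-vanishing}
Theorem \ref{thm:ERL} says that, for $k'=k$, a component of the dual exponential is the restriction to $Y$ of the holomorphic Eisenstein series. The model is Kato's reciprocity law \cite{Kato}. We prove it on a Serre--Tate disc, where it reduces to Poincar\'e duality for a $p$-adic Lie group.

\subsection{Organization}
Section \ref{sec:Eis} constructs integral Eisenstein classes, and Section \ref{sec:symb} maps them to Galois cohomology. Section \ref{sec:zeta} treats zeta integrals, and Section \ref{sec:ES} proves the norm relations. Section \ref{sec:ERL} contains the reciprocity law and completes the proof of the Main Theorem. Section \ref{sec:Sel} proves Corollary \ref{cor:BK}.

\section{General notations}
\begin{itemize}
\item Let $Q$ be the quadratic form and $(\ ,\ )$ its bilinear form. Choose a hyperbolic pair $u,u'\in V$, with orthogonal complement $V_1$. The stabilizer of $\Q u$ in $H$ has unipotent radical $N_H=\{n(x):x\in V_1\}$, where $n(x)y=y+(x,y)u$ for $y\in V_1$.

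\item Let $\psi$ be the standard character of $\A/\Q$. For $\varphi\in\pi$ and $\lambda\in V_1$, let $\varphi_\lambda$ be the Fourier coefficient for $n(x)\mapsto\psi((x,\lambda))$. Some $\varphi_\lambda$ with $Q(\lambda)<0$ is non-zero, and we fix such a $\lambda$. The space $V_0=V_1\cap\lambda^\perp$ is positive definite of dimension $n-1$. For holomorphic $\varphi$ of scalar weight, the restriction of $\varphi_\lambda$ to $\SO(V_0)(\A)$ is invariant under $\SO(V_0)(\mathbb R)$. So we can fix an automorphic representation $\tau$ of $\SO(V_0)$, trivial at infinity, which pairs non-trivially with some $\varphi_\lambda$.

\item Put $V^+=V\oplus\Q w$ with $Q(w)=-Q(\lambda)$, and $G=\SO(V^+)$. Its Shimura variety $X$ has dimension $d=n+1$. The vector $v=\lambda+w$ is isotropic. The stabilizer $P$ of $\langle u,v\rangle$ has Levi factor $M_P=\GL_2\times\SO(V_0)$. The stabilizer $P_v$ of $\Q v$ has Levi factor $\GL_1\times H_\lambda$, where $H_\lambda$ is the stabilizer of $\lambda$ in $H$.

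\item Fix a lattice $\Omega\subset V$ containing $u,u',\lambda$, and put $\Omega^+=\Omega\oplus\Z w$. The set $\Sigma$ consists of the primes $\leq n+3$, those at which $\Omega^+$ is not self-dual, and those at which $\pi$ or $\tau$ is ramified.

\item Fix $\C\cong\Qb_p$ and a large finite extension $L/\Q_p$, with integers $\cO$ and maximal ideal $\mathfrak p$. We extend scalars when characters require it. Put
\[a=k'-d,\qquad b=k-n,\qquad s=(k'-n)/2\geq n/2+1.\]
Let $\sV\subset\mathrm{Sym}^aV^+$ be the span of the $a$-th powers of isotropic vectors. We view $\sW$ as a quotient of $\mathrm{Sym}^bV$. Both have natural lattices $\sV_\cO,\sW_\cO$. Fix a stable lattice $T_f\subset V_f(k')$.

\item Let $\sigma$ be the unitary cuspidal representation of $f$. At a good prime $\ell$, let $x_i=\ell^{-s}\alpha_i$, and let $y_j$ be the Satake eigenvalues of $\tau$ in the standard representation. The Satake eigenvalues of a unitary representation of an orthogonal group in $m$ variables have absolute value at most $\ell^{(m-2)/2}$. Geometric Frobenius has eigenvalues $\ell^{-d/2}x_i$ on $V_f(k')$. Induction is normalized.

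\item For a number field $F$, $H^i(X_F,-)$ is the direct limit over $N$ of the \'etale cohomology of models over $\cO_F[1/N]$. With lattice coefficients, each term is finitely generated.
\end{itemize}

\section{Cohomology and Eisenstein classes}\label{sec:Eis}

\subsection{Eisenstein cohomology}
Let $S$ be a finite set containing $\Sigma$, $p$ and the primes dividing the level of $f$. Let $\mathcal A$ be the sum of the automorphic representations of $\SO(V_0)$ which are trivial at infinity and agree with $\tau$ outside $S$. For an id\`ele class character $\chi$ of $p$-power order, write $\chi(\ell)=\chi_\ell(\ell)$ and
\[I_\chi=\Ind_{P(\A_f)}^{G(\A_f)}(\sigma\chi|\det|^s\otimes\mathcal A).\]
At a prime where $\sigma,\chi,\tau$ are unramified, the representation induced from $\sigma\chi|\det|^s\otimes\tau$ is irreducible. Indeed, all $x_iy_j$ and $x_ix_j$ have absolute value less than $\ell^{-1}$, so the intertwining operators for roots outside $M_P$ are invertible.

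Let $E=V_f(k')^\vee$, and let $E_\chi$ be its twist by $\Fr_\ell\mapsto\chi(\ell)$.

\begin{prop}\label{prop:Eis}
There is a $\Gal_\Q\times G(\A_f)$-equivariant embedding $E_\chi\otimes I_\chi\to H^d(X_\Qb,\sV)$. Its Hecke eigenvalues occur in no other degree. If $K$ is hyperspecial outside $S$, then $E\otimes I_1^K$ is a full generalized eigenspace for the Hecke operators outside $S$.
\end{prop}
\begin{proof}
Use a subscript $s$ for the sum of the generalized eigenspaces having two Satake eigenvalues of absolute value $\ell^s$. Interior cohomology is unitary and $s>d/2$, so it has no such part.

By Kostant's theorem, the cohomology of the Borel--Serre boundary $\partial$ is built from the interior cohomology of Levi subgroups. The central exponents are read off from signed permutations of the infinitesimal character
\[(a+d/2,\ (n-1)/2,\ (n-3)/2,\dots).\]
Only one entry exceeds $d/2$, so only cusp forms on the $\GL_2$-factor of $M_P$ contribute to $H^*(\partial)_s$. The two entries on this factor must be $\pm(a+d/2,-(n-1)/2)$. They give cusp forms of weight $k'$ and trivial coefficients on $\SO(V_0)$. The Kostant representatives have lengths $n$ and $n-1$. Thus $H^*(\partial)_s$ lies in degree $d$, with exponent $s$, and in degree $d-1$, with exponent $-s$.

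The Eisenstein series converge since $s>n/2$. Hence $H^d(X)_s\to H^d(\partial)_s$ is onto \cite{Schw}, and so bijective. Then $H^{d+1}_c(X)_s=0$, and $H^{d-1}(X)_s=0$ by duality.

By \cite{Pink}, Galois acts on $H^d(\partial)_s$ through the cuspidal $H^1$ of the modular curves in the Baily--Borel boundary. The Hecke module there is $\sigma\chi|\det|^{s+n/2}$. Geometric Frobenius acts with eigenvalues $\ell^{1/2}$ times the inverses of its Satake eigenvalues, that is, $\ell^{d/2}(x_i\chi(\ell))^{-1}$. This is $E_\chi$. The last assertion follows from strong multiplicity one for $\GL_2$, since the $x_i$ and $y_j$ are separated by their sizes.
\end{proof}

Suppose that $\chi$ factors through $\Q(M)$. By the Hochschild--Serre spectral sequence, $\mathrm{id}_E\otimes\Phi$ lifts uniquely to a Hecke eigenclass
\[e(\Phi)\in H^d(X_{\Q(M)},\sV\otimes V_f(k')),\qquad\Phi\in I_\chi.\]
For $\ell\nmid M$, the element $\Fr_\ell$ acts on $e(\Phi)$ by $\chi(\ell)$.

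\subsection{Integrality}
\begin{defn}\label{def:P}
Let $\cP$ be the set of primes $\ell\notin S$ such that $\ell\equiv1\bmod p$, the groups $G$ and $H$ split at $\ell$, and
\[x_ix_j\not\equiv1,\qquad x_iy_j\not\equiv1\pmod{\mathfrak p}\qquad\text{for all }i,j.\]
\end{defn}

For $\ell\in\cP$ let $\Delta_\ell$ be the maximal $p$-quotient of $\mathbb F_\ell^\times$. Let $K_{0,\ell}\subset G(\Z_\ell)$ be the preimage of $P(\mathbb F_\ell)$. Let $K_{1,\ell}$ be the kernel of the map $K_{0,\ell}\to\Delta_\ell$ given by the determinant of $\GL_2$.

Let $\Phi^\dagger_\ell\in I_{\chi,\ell}$ be the section supported on $PK_{0,\ell}$, fixed by $K_{1,\ell}$, whose value at $1$ is the spherical vector twisted by $\chi_\ell$. If $\chi_\ell$ is unramified, its trace from $K_{0,\ell}$ to $G(\Z_\ell)$ is the spherical section $\Phi^0_\ell$.

Consider the double cosets $K_{1,\ell}mK_{1,\ell}$, for $m\in M_P(\Q_\ell)$ contracting the opposite unipotent radical. They span a copy of the positive part of the commutative Hecke algebra of $M_P$, and $\Phi^\dagger_\ell$ is an eigenvector. Let $\mathfrak n_\ell$ be the resulting maximal ideal modulo $\mathfrak p$. Let $\mathfrak m_\ell$ be the maximal ideal of the spherical Hecke algebra of $G$ attached to $I_1$.

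\begin{lem}\label{lem:TW}
The trace $H^*(X_{K_{0,\ell},\Qb},\sV_\cO)_{\mathfrak n_\ell}\to H^*(X_{G(\Z_\ell),\Qb},\sV_\cO)_{\mathfrak m_\ell}$ is an isomorphism.
\end{lem}
\begin{proof}
This is the usual Taylor--Wiles argument; compare \cite{KT}. It suffices to work modulo $\mathfrak p$. As $\ell\equiv1$, the Iwahori Hecke algebra is the group algebra of $X_*\rtimes\mathfrak W$, where $X_*$ is the cocharacter lattice and the Weyl group $\mathfrak W$ has order prime to $p$. Let $B$ be the cohomology at Iwahori level. Before localization, the two groups are $B^{\mathfrak W_{M_P}}$ and $B^{\mathfrak W}$.

By Definition \ref{def:P}, the stabilizer $\mathfrak W_x$ of the residual Satake parameter $x$ lies in $\mathfrak W_{M_P}$. Projection to the generalized eigenspace $B_x$ therefore identifies both localizations with $B_x^{\mathfrak W_x}$. The trace becomes the identity.
\end{proof}

Fix a neat level $K$, hyperspecial outside $S$. Let $K_M$ be obtained from $K$ by using $K_{1,\ell}$ at each $\ell\mid M$.

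\begin{prop}\label{prop:int}
Let $\Phi\in I_1^K$. After removing finitely many primes from $\cP$, there are vectors $\Phi_{M,\chi}\in I_\chi^{K_M}$, for all $M$ and all characters $\chi$ of $\Gal(\Q(M)/\Q)$, such that:
\begin{enumerate}
\item $\Phi_{1,1}$ is a non-zero multiple of $\Phi$;
\item $\Phi_{M,\chi}$ has component $\Phi_\ell^\dagger$ at each $\ell\mid M$, and is the trace of $\Phi_{M\ell,\chi}$ for each $\ell\nmid M$;
\item $\sum_\chi e(\Phi_{M,\chi})$ comes from $H^d(X_{K_M,\Q(M)},\sV_\cO\otimes T_f)$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose an integral Hecke operator $\mathfrak t$, supported outside $S$, for which $E\otimes I_1^K$ is a full generalized eigenspace in $H^*(X_{K,\Qb},\sV)$. Remove its support from $\cP$. Put $h=\dim E\otimes I_1^K$.

\emph{A complex of finite rank.} Let $\Lambda_M=\cO[\prod_{\ell\mid M}\Delta_\ell]$ and $\Lambda=\varprojlim\Lambda_M$. Let $C_M$ be the localization of $R\Gamma(X_{K_M,\Qb},\sV_\cO)$ at $\mathfrak n_\ell$ for $\ell\mid M$ and at $\mathfrak m_\ell$ for the other $\ell\in\cP$. It is perfect over $\Lambda_M$. By Lemma \ref{lem:TW}, the trace gives $C_{M\ell}\otimes^{\mathbf L}\Lambda_M\cong C_M$. Choosing minimal models successively, we get a bounded complex $C$ of finite free $\Lambda$-modules with $C\otimes\Lambda_M=C_M$.

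We identify each $\chi$ with a character of $\Lambda$ by restricting it to the local units. The eigenvalue of $\mathfrak t$ on $I_\chi$ is $\chi(\mathfrak t_0)$ for some $\mathfrak t_0\in\Lambda$. Lifting homotopies successively, we represent $\mathfrak t-\mathfrak t_0$ by a chain endomorphism $\xi$ of $C$.

At $\chi=1$, choose a homotopy contracting an acyclic complement to the cohomology over $L$. Scale it, lift it to $C$, and modify $\xi$ by a general multiple of it. We may then assume that the generalized kernel of $\xi$ on $\bigoplus_iC^i_1\otimes L$ has dimension $h$ and lies in degree $d$.

\emph{The projector.} For every $\chi$, the Eisenstein classes with components $\Phi^\dagger_\ell$ form an $h$-dimensional subspace $\mathcal E_\chi\subset H^d(C\otimes\chi)$ killed by $\xi$. The characters separate the elements of $\Lambda$. So the characteristic polynomial of $\xi$ on $C^d$ is divisible by $Z^h$. Put
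\[A(Z)=Z^{-h}\prod_i\det(Z-\xi\mid C^i),\qquad D=A(0),\qquad\varepsilon=D\cdot A(\xi).\]
Then $D$ is non-zero at $\chi=1$, and $\varepsilon=0$ on $C^i$ for $i\neq d$ by Cayley--Hamilton. If $\chi(D)=0$, then $\varepsilon$ vanishes at $\chi$. Otherwise the generalized kernel of $\xi$ at $\chi$ maps isomorphically to $\mathcal E_\chi$, and $\varepsilon$ is $\chi(D)^2$ times the projector onto it.

Hence $\varepsilon C^d$ consists of cocycles whose classes lie in $\mathcal E_\chi$ for every $\chi$. Also $\varepsilon$ kills the torsion of $H^d(C_M)$. Indeed, if a cocycle has torsion class, its image under $\varepsilon$ vanishes at every $\chi$ as a cochain.

\emph{Galois equivariance.} Let $t_1,t_2$ be a basis of $T_f^\vee$. Choose an element of $\varepsilon C^d$ whose class at $M=1$ is a non-zero multiple of $t_1\otimes\Phi$. It gives trace-compatible classes $e'_M\in H^d(C_M)$.

The field $\mathcal K=\bigcup\Q(M)$ is abelian and pro-$p$ with $p$ odd, so $E$ is absolutely irreducible over $\mathcal K$. Choose $g_{i1}\in\cO[\Gal_{\mathcal K}]$ acting on $E$ as a fixed non-zero multiple of the matrix units. The integral class $\sum_ig_{i1}e'_M\otimes t_i^\vee$ has rational image $\sum_\chi\mathrm{id}_E\otimes\Phi'_{M,\chi}$. The vectors $\Phi'_{M,\chi}$ satisfy (1) and (2).

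\emph{Absolute classes.} View $\varepsilon$, composed with the localization, as a Hecke operator. It kills the torsion in degree $d$ and all geometric cohomology in other degrees. One application makes our class invariant under $\Gal_{\Q(M)}$. A further $d$ applications kill its Hochschild--Serre differentials, so it lifts to integral absolute cohomology. After $d+1$ more, the lift is rationally the Hecke eigenlift. So we may take $\Phi_{M,\chi}=\chi(D)^{4d+4}\Phi'_{M,\chi}$.
\end{proof}

\section{The symbol map}\label{sec:symb}

\subsection{Measures}
For $m\geq1$ put
\[\cC_m=\{x\in\Omega^+_p:\ Q(x)=0,\ x\in\Z_p^\times v+p^m\Omega_p^+\}.\]
Let $K(m)\subset G(\Z_p)$ be its stabilizer. Then
\[J(m)=H\cap K(m)=\{h\in H(\Z_p):h\lambda\equiv\lambda\bmod p^m\}.\]
Write $X_m,Y_m$ for the varieties with these levels at $p$. Both $J(m)/J(m+1)$ and $K(m)/K(m+1)$ have $p^d$ elements, so $Y_{m+1}=Y_m\times_{X_m}X_{m+1}$.

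Let $t\in G(\Q_p)$ be the element $p^{-1}$ of the $\GL_1$-factor of $P_v$. Then $pt\,\cC_m=\cC_{m+1}$. Let $\cD_a$ be the $\cO$-dual of the continuous functions on $\cC_1$ which are homogeneous of degree $a$. The operator
\[U=\sum_{g\in K(1)/K(2)}g\circ pt\]
acts on the cohomology of $X_1$ with coefficients in $\cD_a$ or $\sV_\cO$. On $\sV$, and so on $I_\chi$, the symbol $pt$ means $p^at$.

The map $\cD_a\to\sV_\cO$, $\mu\mapsto\int x^a\,d\mu$, is an isomorphism on $U$-ordinary cohomology, geometric or absolute. This is Hida's control argument: $(pt)^m$ contracts $\cC_1$ to the line through $v$, so it tends to zero on the kernel and the cokernel. Thus an ordinary class $e\in H^d(X_1,\sV_\cO\otimes T_f)$ has a unique ordinary lift $\mu_e$. Define
\begin{align*}
e_m&=\int_{\cC_m}x^a\,d\mu_e\in H^d(X_m,\sV_\cO\otimes T_f),\\
z_m(e)&=\int_{\cC_m}(x,w)^{a-b}x_V^{\,b}\,d\mu_e\big|_{Y_m}\in H^d(Y_m,\sW_\cO\otimes T_f).
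\end{align*}
Here $x_V$ is the projection of $x$ to $V$, and $(x,w)$ is a unit on $\cC_1$. Both systems are compatible with traces in $m$. Only one term of $U^{m-1}$ has support meeting $\cC_m$, so
\begin{equation}\label{eq:em}
e_m=(p^at)^{m-1}U^{1-m}e.
\end{equation}
The maps $z_m$ commute with $H(\A_f^p)$.

\subsection{Projection to the $\pi$-component}
Fix $r\geq1$, and take $K=K^pK(1)$. Fix a level $J=J^pJ(r)\subset K$ for $Y$, hyperspecial outside $S$. Since $\pi$ is of general type, some Hecke operator kills $H^{n+1}(Y_{J,\Qb},\sW_\cO)$ and is a non-zero scalar on $V_\pi$. The Hochschild--Serre spectral sequence therefore gives a map
\[H^{n+1}(Y_{J,F},\sW\otimes V_f(k'))\longrightarrow H^1(F,W).\]
It sends integral classes into the image of $H^1(F,T)$, for a lattice $T$ independent of $F$. For an ordinary $\Phi\in I_\chi$ fixed by $J^p$, let $c(\Phi)$ be the image of $z_r(e(\Phi))$.

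\begin{lem}\label{lem:geom}
If $k'>k$, then $c(\Phi)$ is the class of an extension occurring as a subquotient of $H^d(X_{r,\Qb},Y_{r,\Qb};\sV)$. It is de Rham at $p$.
\end{lem}
\begin{proof}
Here $a\geq b$, so the integrand defining $z_r$ is an $H$-equivariant linear function of $x^a$. Thus $z_r(e)$ is the image of $e_r|_{Y_r}$ under a map $\sV|_H\to\sW$.

The Hodge filtration of $H^*(Y,\sV)$ has jumps at most $n+a<k'$. The irreducible representation $E_\chi$ has a jump at $k'$. So $E_\chi$ restricts to zero in $H^d(Y_\Qb,\sV)$, and the sequence of the pair gives the extension.

On the $\mathrm{GSpin}$ cover, $\sV$ is a Tate twist of a summand of the cohomology of a power of the Kuga--Satake abelian scheme. The extension thus occurs in the relative cohomology of varieties, which is de Rham \cite{Bei}.
\end{proof}

\section{Zeta integrals and local formulas}\label{sec:zeta}

\subsection{The integral formula}
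Let $\Phi\in I_\chi$ be induced from $\tau$. Complete it by the holomorphic section of weight $k'$ at infinity. Its Eisenstein series $F(\Phi)$ converges, and is a holomorphic form of weight $k'$ on $X$. We recall from \cite{GPSR} the unfolding of
\[\mathcal Z(\Phi,\varphi)=\int_{H(\Q)\backslash H(\A)}F(\Phi)(h)\overline{\varphi(h)}\,dh,\qquad\varphi\in\pi.\]
For $n=3$ this is Furusawa's integral \cite{Fur}.

The group $H$ has two orbits on isotropic planes. The planes inside $V$ contribute zero, as $\pi$ is cuspidal. The other orbit is open. Its stabilizer $H\cap P$ is $\GL_1\ltimes R$, where $R=\SO(V_0)N_H$, and it maps onto the mirabolic subgroup of $\GL_2$. The Whittaker expansion $\Phi(h)=\sum_{c\in\Q^\times}\Wh_\Phi(ch)$ gives
\[\mathcal Z(\Phi,\varphi)=\int_{R(\A)\backslash H(\A)}\langle\Wh_\Phi(h),\varphi_\lambda(h)\rangle\,dh,\]
where the pairing is the Petersson product on $\SO(V_0)$.

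This converges absolutely at our value of $s$. Let $\mathrm{diag}(m_1,m_2)$ be the $\GL_2$-part of $h$ in the Iwasawa decomposition of $G$. Contracting $h^{-1}(u\wedge v)$ with $w$ shows that $|m_2|\ll1$, so $|m_1/m_2|\gg|m_1m_2|$. Rankin's bound then gives
\[\sum_c|\Wh_\Phi(ch)|\ll|m_1m_2|^{s+n/2}\bigl(1+|m_1m_2|^{-1/2}\bigr).\]
The corresponding Eisenstein series converge, since $s-1/2>n/2$.

By uniqueness of Bessel models \cite{GGP}, $\mathcal Z$ is a product of absolutely convergent local integrals $\mathcal Z_\ell$. Enlarge $S$ so that the Bessel pairing is non-zero on vectors which are spherical outside $S$. At $\ell\notin S$, normalize the spherical integrand to be $1$ at $h=1$, and give $H(\Z_\ell)$ and $R(\Z_\ell)$ volume $1$. For $\ell\in\cP$ and $\chi_\ell$ unramified, the computation of \cite{GPSR} (see also \cite{JZ}) reads
\begin{equation}\label{eq:unr}
\mathcal Z_\ell(\Phi_\ell^0,\varphi^0_\ell)=\frac{L(s+\frac12,\pi_\ell\times\sigma_\ell\chi_\ell)}{L(s+1,\tau_\ell\times\sigma_\ell\chi_\ell)\,L(2s+1,\sigma_\ell\chi_\ell,\varrho)}=\frac{R_\ell(\chi(\ell))}{P_\ell(\chi(\ell))}.
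\end{equation}
Here $\varrho=\mathrm{Sym}^2$ for even $n$ and $\varrho=\wedge^2$ for odd $n$. The polynomial $R_\ell(X)$ is a product of factors $1-\ell^{-1}x_iy_jX$ and $1-\ell^{-1}x_ix_jX^2$. By Definition \ref{def:P}, $R_\ell(1)$ is a $p$-adic unit.

\begin{prop}\label{prop:nonzero}
If $k'=k$, then $\mathcal Z$ is not identically zero.
\end{prop}
\begin{proof}
Take $\varphi$ holomorphic. On the cone over the symmetric domain of $H$, the archimedean parts of $\Wh_\Phi$ and $\varphi_\lambda$ are both given by
\[z\mapsto(z,u)^{-k}\exp\bigl(\pm2\pi i(z,\lambda)/(z,u)\bigr),\]
with the same sign, on the component where this decays. So $\mathcal Z_\infty$ is the integral of an absolute square.

Absolute convergence gives $\sum_\ell|\mathcal Z_\ell(\Phi^0_\ell,\varphi^0_\ell)-1|<\infty$. Hence the product over almost all $\ell$ is non-zero. At each remaining prime, take $\Phi_\ell$ with small support modulo $P$, and with Kirillov function supported near $1$. As $H\to P\backslash G$ is open, $\mathcal Z_\ell$ is then a volume times the local Bessel pairing, which we can make non-zero.
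\end{proof}

\subsection{Formula for tame norm relations}
Let $\ell\in\cP$, and let $K_1(\ell^4)$ be the subgroup of $K_{1,\ell}$ reducing into $P$ modulo $\ell^4$. Let $A_\ell$ be translation by the scalar $\ell^{-3}\in\GL_2\subset M_P$, followed by the trace to $K_1(\ell^4)$. If $\chi_\ell$ is unramified, $A_\ell\Phi^\dagger_\ell$ is supported on $PK_1(\ell^4)$. Its value at $1$ is $\kappa_\ell\chi(\ell)^{-6}$ times the spherical vector, for a $p$-adic unit $\kappa_\ell$ independent of $\chi$.

Let $H(\ell^4)$ be the principal congruence subgroup. Put $\nu=n(\lambda/\ell)$ and
\[J_\ell=(1+\ell\Z_\ell)\,R(\Z_\ell)\,H(\ell^4),\]
where $1+\ell\Z_\ell\subset\GL_1\subset H\cap P$. Then $J_\ell\subset K_1(\ell^4)$ and $\nu^{-1}J_\ell\nu\subset H(\Z_\ell)$. Define
\[\delta_\ell=\sum_{h\in H(\Z_\ell)/\nu^{-1}J_\ell\nu}h\nu^{-1}A_\ell-\sum_{h\in H(\Z_\ell)/J_\ell}hA_\ell.\]

\begin{prop}\label{prop:tame}
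Let $\chi_\ell$ be unramified. Every $H(\Q_\ell)$-equivariant map $\mathfrak z\colon I_{\chi,\ell}\to\pi_\ell$ satisfies
\[\mathfrak z(\delta_\ell\Phi_\ell^\dagger)=-\ell\kappa_\ell\chi(\ell)^{-6}\,\frac{P_\ell(\chi(\ell))}{R_\ell(\chi(\ell))}\,\mathfrak z(\Phi_\ell^0).\]
\end{prop}
\begin{proof}
Since $I_{\chi,\ell}$ is irreducible, the space of such maps has dimension at most one \cite{Wal}. Both sides are spherical. So it suffices to test the identity on $\mathcal Z_\ell(-,\varphi_\ell^0)$. By invariance,
\[\mathcal Z_\ell(\delta_\ell\Phi^\dagger_\ell,\varphi_\ell^0)=\Vol(J_\ell)^{-1}\mathcal Z_\ell\bigl(A_\ell\Phi_\ell^\dagger,(\nu-1)\varphi_\ell^0\bigr).\]
The map $H\to P\backslash G$ is smooth over $\Z_\ell$. So the integrand on the right is supported on the sets $R(\Q_\ell)cJ_\ell$, for $c\in\Q_\ell^\times/(1+\ell\Z_\ell)$.

The Whittaker factor vanishes unless $c\in\Z_\ell$. The Bessel factor is $\psi(c(\lambda,\lambda)/\ell)-1$ times the spherical one, so it vanishes for $c\in\ell\Z_\ell$. The right side is therefore
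\[\kappa_\ell\chi(\ell)^{-6}\sum_{c\in\mathbb F_\ell^\times}\bigl(\overline\psi(c(\lambda,\lambda)/\ell)-1\bigr)=-\ell\kappa_\ell\chi(\ell)^{-6}.\]
Now compare with \eqref{eq:unr}.
\end{proof}

\subsection{The test vector at $p$}\label{sec:atp}
Order the $x_i$ at $p$ so that $\gamma=p^{a+d/2}x_1$ is the unit root of $f$. Let $I_p$ be induced from $\sigma_p|\det|^s\otimes\tau_p$. Being irreducible, it can be written as $\Ind_{P_v}^G(\mu\otimes I')$. Here $\mu$ is unramified with $\mu(p)=x_1^{-1}$, and $I'$ is irreducible with a spherical vector $\xi_0$. Let $\Phi_{p,m}$ be the $K(m)$-fixed section supported on $P_vK(m)$ with value $\xi_0$ at $1$. Then
\[p^at\,\Phi_{p,m}=\gamma\Phi_{p,m+1},\qquad U\Phi_{p,1}=\gamma\Phi_{p,1}.\]
The other eigenvalues of $U$ come from the other exponents of the Jacquet module, and are not units. Those coming from $\sigma$ have valuations $k'-1$, $a+1$ and $2a+d$. The rest have valuation at least $a+2$, because $p^{(n-3)/2}y_j$ is integral. The same holds for every constituent of $\mathcal A$. So the dimension of the ordinary part at $p$ does not depend on $f$.

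\begin{prop}\label{prop:atp}
If $\mathfrak z\colon I_p\to\pi_p$ is a non-zero $H(\Q_p)$-equivariant map, then $\mathfrak z(\Phi_{p,r})\neq0$ for large $r$.
\end{prop}
\begin{proof}
The group $H$ has two orbits on isotropic lines in $V^+$. The closed orbit gives a quotient of $I_p|_H$ which is parabolically induced, with character $\mu|\cdot|^{1/2}$ on $\GL_1$. Its value at $p$ has absolute value $p^{s-1/2}>p^{n/2}$, so it is not a Satake eigenvalue of $\pi_p$. Hence $\mathfrak z$ is non-zero on the sections supported on the open orbit $H_\lambda\backslash H$.

On these sections Frobenius reciprocity gives
\[\langle\mathfrak z(\Phi),\varphi\rangle=\int_{H_\lambda\backslash H}l(\Phi(h),h\varphi)\,dh\]
for a non-zero $H_\lambda$-invariant form $l$ on $I'\otimes\pi_p^\vee$. As $\xi_0$ generates $I'$, some $\varphi$ has $l(\xi_0,\varphi)\neq0$. After averaging over $H_\lambda(\Z_p)$, it is fixed by $J(r)$ for large $r$. The restriction of $\Phi_{p,r}$ to $H$ is supported on $H_\lambda J(r)$. So the integral is a volume times $l(\xi_0,\varphi)$.
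\end{proof}

\section{Euler system elements and norm relations}\label{sec:ES}
\begin{thm}\label{thm:ES}
For every ordinary $\Phi\in I_1^K$ there are classes $c_M$ satisfying (1) and (2) of the Main Theorem, such that $c_1$ is a non-zero scalar multiple of $c(\Phi)$.
\end{thm}
\begin{proof}
Apply the ordinary projector to the vectors of Proposition \ref{prop:int}. This preserves their properties. Put
\[c'_M=\sum_\chi c\Bigl(\prod_{\ell\mid M}\delta_\ell\cdot\Phi_{M,\chi}\Bigr)\in H^1(\Q(M),W).\]
Each $\delta_\ell$ is built from translations, restrictions and traces, first on $X$ and then on $Y$. So $c'_M$ comes from $H^1(\Q(M),T)$.

Corestriction from $\Q(M\ell)$ kills the terms with $\chi$ ramified at $\ell$, and multiplies the others by $|\Delta_\ell|$. For the latter, write $\Phi_{M,\chi}=\Phi^0_\ell\otimes\Phi'$. Proposition \ref{prop:int}(2) says that $|\Delta_\ell|\Phi_{M\ell,\chi}=\Phi_\ell^\dagger\otimes\Phi'$.

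Letting the level of $Y$ at $\ell$ vary, the symbol map gives an $H(\Q_\ell)$-equivariant map $I_{\chi,\ell}\to\pi_\ell\otimes H^1(\Q(M),W)$. Proposition \ref{prop:tame} yields
\[\cores c'_{M\ell}=\upsilon_\ell P_\ell(\Fr_\ell)c'_M,\qquad\upsilon_\ell=-\ell\kappa_\ell\Fr_\ell^{-6}R_\ell(\Fr_\ell)^{-1}.\]
Extend $\Fr_\ell$ to $\mathcal K$ by letting it act trivially on $\Q(\ell)$. Then $\upsilon_\ell$ is a unit in the local ring $\cO[[\Gal(\mathcal K/\Q)]]$. The classes $\prod_{\ell\mid M}\upsilon_\ell^{-1}\cdot c'_M$ satisfy (1) rationally.

Since $W$ has non-zero weight, $H^0(\mathcal K,W)=0$. So a single power of $p$ kills the torsion of every $H^1(\Q(M),T)$. Multiplying integral lifts by it gives (1) exactly. Part (2) is Lemma \ref{lem:geom}.
\end{proof}

\section{The explicit reciprocity law}\label{sec:ERL}
In the first three subsections $k'=k$, so that $b=a+1$. We suppress the extension of scalars from $\Z_p$ to $\cO$.

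\subsection{Hodge--Tate maps}
Let $\omega$ be the bundle of forms of weight one, so that $\Omega_X^d=\omega^d$ and $\Omega_Y^n=\omega^n$. On the pro-\'etale sites, the Hodge--Tate filtrations give quotient maps
\[\sV\otimes\widehat\cO\to\omega^a\otimes\widehat\cO(-a),\qquad\sW\otimes\widehat\cO\to\omega^b\otimes\widehat\cO(-b).\]
Fix a non-zero $\Gal_{\Q_p}$-equivariant map $\eta\colon T_f\to\cO_{\C_p}(k)$.

On a smooth rigid variety of dimension $j$ over a discretely valued field, the $j$-th and $(j+1)$-st direct images of $\widehat\cO(j)$ on the \'etale site are $\Omega^j$ and $\Omega^j\log\chi_{\rm cyc}$ \cite[Proposition 6.16]{Sch}. Under this identification the Kummer class $[q]$ of a unit corresponds to $d\log q$. We obtain Hecke-equivariant maps
\begin{align*}
\theta_X&\colon H^d(X_{\Q_p},\sV\otimes V_f(k))\to H^0(X^{\rm an},\omega^k),\\
\theta_Y&\colon H^{n+1}(Y_{\Q_p},\sW\otimes V_f(k))\to H^0(Y^{\rm an},\omega^k).
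\end{align*}

Over $\C_p$, the same construction in the middle degree is the projection onto the summand of the Hodge--Tate decomposition given by modular forms of weight $k$ \cite{DLLZ}. This has two consequences.
\begin{itemize}
\item By Proposition \ref{prop:Eis}, the image of $\theta_X\circ e$ on $I_1$ contains the Klingen series $F(\Phi)$.
\item By functoriality of the Hochschild--Serre spectral sequence, the $\pi$-component of $\theta_Y(z_r(e(\Phi)))$ is, up to sign, a linear image of $\exp^*c(\Phi)$.
\end{itemize}

\begin{thm}\label{thm:ERL}
There is a constant $C_r\in\C_p^\times$ such that, for every ordinary class $e\in H^d(X_{1,\Q_p},\sV\otimes V_f(k))$ of any tame level,
\[\theta_Y(z_r(e))=C_r\cdot\theta_X(e_r)|_{Y_r}.\]
\end{thm}

\subsection{Serre--Tate discs}
At hyperspecial level, $X$ and $Y$ have smooth integral models \cite{MP}. Fix an ordinary $\overline{\mathbb F}_p$-point of the model of $Y$. We use the following consequences of Serre--Tate theory for the Kuga--Satake family \cite{Katz,Noot}.

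The completed local rings of the two models are
\[B^+=\breve\Z_p[[q_1-1,\dots,q_d-1]],\qquad B=B^+/(q_d-1).\]
Over $B^+[1/p]$, the local system $\Omega_p^+$ is filtered, with graded pieces $\Z_p(1)$, a constant piece, and a quotient $\Z_p(-1)$. Write $x\mapsto\bar x$ for the quotient map. The isotropic lines modulo $p^m$ on which it is surjective form the torsor of $p^m$-th roots of $(q_1,\dots,q_d)$. The quotient map induces the Hodge--Tate quotient and trivializes $\omega$. In this trivialization, the Kodaira--Spencer isomorphisms send $1$ to non-zero constant multiples of $\bigwedge d\log q_i$.

Put $q_i^{(m)}=q_i^{1/p^m}$. Over $B$, the element $q_d^{(m)}$ is a root of unity. The lines inside $\Omega_p$ correspond to $q_d^{(m)}=1$. Those on which $(x,w)$ is a unit correspond to primitive roots $\zeta_m$. We thus get maps to $X_m$ and $Y_m$ from the generic fibres of
\[B_m^+=\breve\Z_p[[q^{(m)}_1-1,\dots,q^{(m)}_d-1]],\qquad B_m=\breve\Z_p[\zeta_m][[q_1^{(m)}-1,\dots,q_n^{(m)}-1]].\]
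For $m\geq r\geq1$ these are the full preimages of the discs at level $r$, and $B_m=B_m^+\otimes_{B_r^+}B_r$.

For such a ring $A$, with its $p$-adic topology, write $H^i(A,-)$ for the $v$-cohomology of $\mathrm{Spd}(A[1/p],A)$. Let $A_\infty$ be the completed ring obtained by adjoining all $p$-power roots of $1$ and of the $q_i$. Let $\Gamma_A$ be the Galois group of this tower.

\begin{lem}\label{lem:almost}
Fix $i$ and $l$. For $1\leq m\leq\infty$, the maps
\[H^i(\Gamma_A,A(l)/p^m)\to H^i(\Gamma_A,A_\infty(l)/p^m)\to H^i(A,\widehat\cO^+(l)/p^m)\]
have kernels and cokernels killed by a power of $p$ independent of $m$.
\end{lem}
\begin{proof}
The ring $A_\infty$ is perfectoid, so the second map is handled by almost acyclicity. For the first, decompose $A_\infty$ by the fractional parts of the exponents of the $q_i$. On each non-trivial summand, the cohomology of the geometric part of $\Gamma_A$ is killed by $\zeta_1-1$. On the remaining summand, apply Tate's estimates for normalized traces in the cyclotomic tower \cite[\S3]{Tate}. Compare \cite[Lemma 5.5]{Sch}.
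\end{proof}

\subsection{Proof of Theorem \ref{thm:ERL}}
We may assume that $e$ is integral.

\emph{The class on $X$.} Applying $x\mapsto\bar x$ and $\eta$ to $e_m$ gives $\bar e_m\in H^d(B_m^+,\widehat\cO^+(d))$. By Lemma \ref{lem:almost},
\begin{equation}\label{eq:G}
p^c\bar e_m=G_m\cup[q_1^{(m)}]\cup\dots\cup[q_d^{(m)}],\qquad G_m\in B_m^+.
\end{equation}
The rings $B_m^+$ are all isomorphic, so $c$ is independent of $m$. On a closed subdisc, $G_m\bigwedge d\log q_i^{(m)}$ is the expansion of $p^c\theta_X(e_m)$. The $e_m$ are trace-compatible. It follows that $G_r$ is the normalized trace of $G_m$ from $B_m^+$ to $B_r^+$.

\emph{Restriction to $Y$.} In the same way $z_m(e)$ gives $\bar z_m\in H^{n+1}(B_m,\widehat\cO^+(n))$. The integrands for $\bar z_m$ and $\bar e_m$ differ by the factor $\bar x/(x,w)$. On $\cC_m$ this factor is congruent to a fixed generator $\epsilon_m$ of $\Z/p^m(-1)$. So \eqref{eq:G} gives
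\[p^c\bar z_m\equiv G_m|_{B_m}\cup\vartheta_m\pmod{p^m},\qquad\vartheta_m=[q_1^{(m)}]\cup\dots\cup[q_n^{(m)}]\cup[\zeta_m]\otimes\epsilon_m.\]

\emph{Poincar\'e duality.} The group $\Gamma_m=\Gamma_{B_m}=p^m\Z_p(1)^n\rtimes(1+p^m\Z_p)$ is uniform of dimension $n+1$. For any coefficient module $N$, duality identifies $H^{n+1}(\Gamma_m,N(n))$ with the coinvariants $N_{\Gamma_m}$. Corestriction becomes the natural projection.

The $n+1$ Kummer classes in $\vartheta_m$ reduce to a basis of $H^1(\Gamma_m,\mathbb F_p)$. By Lazard's theorem, $H^*(\Gamma_m,\mathbb F_p)$ is the exterior algebra on this space. Hence $\vartheta_m$ corresponds to a unit $u_m\in\Z/p^m$, which does not depend on $e$. As $\bar z_r$ is the corestriction of $\bar z_m$, the class $p^c\bar z_r$ modulo $p^m$ is represented by
\[u_mG_m|_{B_m}\in(B_\infty/p^m)_{\Gamma_r}.\]

The normalized trace $B_\infty\to B_r$ is integral because $r\geq1$. It factors through the coinvariants and sends $G_m|_{B_m}$ to $G_r|_{B_r}$. By Lemma \ref{lem:almost}, it induces an isomorphism $H^{n+1}(B_r,\widehat\cO(n))\cong B_r[1/p]$. It also preserves our congruences, with a loss of precision independent of $m$.

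Let $m\to\infty$ along a subsequence on which $u_m$ converges to some $u_\infty\in\Z_p^\times$. Then $p^c\bar z_r$ corresponds to $u_\infty G_r|_{B_r}$. The element $1\in B_r[1/p]$ corresponds to a non-zero constant multiple of $[q_1]\cup\dots\cup[q_n]\cup\log\chi_{\rm cyc}$. So the asserted identity holds on a closed subdisc, with a non-zero constant independent of $e$.

\emph{Globalization.} Lift the disc to the tower of tame levels. By analytic continuation, the identity holds on one geometric component of this tower, for all $e$. Both sides are $H(\A_f^p)$-equivariant in $e$. By weak approximation, $H(\A_f^p)$ permutes the components transitively. \qed

\begin{proof}[Proof of part (3) of the Main Theorem]
By Propositions \ref{prop:nonzero} and \ref{prop:atp}, there are $\Phi^p$ and $r$ such that $F(\Phi^p\otimes\Phi_{p,r})|_Y$ has a non-zero $\pi$-component. Choose $S$, $K$ and $J$ accordingly.

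The form $F(\Phi^p\otimes\Phi_{p,1})$ is ordinary, so it equals $\theta_X(e(\Phi))$ for an ordinary $\Phi\in I_1^K$. By \eqref{eq:em}, $\theta_X(e(\Phi)_r)=F(\Phi^p\otimes\Phi_{p,r})$. Theorem \ref{thm:ERL} gives $\exp^*c(\Phi)\neq0$. Now apply Theorem \ref{thm:ES}.
\end{proof}

\subsection{Variation of the weight}
As $f$ is ordinary, $E|_{\Gal_{\Q_p}}$ contains a line $E_0$ on which inertia acts by $\chi_{\rm cyc}^{-1}$.

\begin{prop}\label{prop:family}
Let $f$ have weight $k$.
\begin{enumerate}
\item For every ordinary $\Phi$, the image of $c(\Phi)$ in $H^1(\Q_p,V_\pi\otimes E_0^\vee)$ is de Rham.
\item Suppose that $c$ is non-zero for $f$. Then it is non-zero for the members of the Hida family of $f$ whose weight is close enough to $k$.
\end{enumerate}
\end{prop}
\begin{proof}
Replace $\cD_a$ by the module $\cD$ of all measures on $\cC_1$. In the definition of $z_r$, replace $(x,w)^a$ by the group element $[(x,w)]\in\cO[[\Z_p^\times]]$. This gives a Galois-equivariant morphism
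\[R\Gamma(X_{1,\Qb},\cD)^{\rm ord}\longrightarrow R\Gamma(Y_{r,\Qb},\sW_\cO)\otimes\cO[[\Z_p^\times]],\]
which specializes to the symbol map at each weight $a'$. By the control argument of Section \ref{sec:symb}, the source is perfect and specializes to ordinary cohomology.

Localize the source at the weight $a$ and the Eisenstein eigenvalues, and the target at $\pi$. By Proposition \ref{prop:Eis}, over a small disc $\mathcal B$ around $a$ the source becomes a free module $\mathcal E$ in degree $n+1$. The target becomes $V_\pi\otimes\cO(\mathcal B)$ in degree $n$. The morphism is therefore an extension of families of Galois representations
\[0\to V_\pi\otimes\cO(\mathcal B)\to\mathcal M\to\mathcal E\to0.\]

The nearby classical members of the Hida family have the same local types away from $p$ as $f$. By Section \ref{sec:atp}, their ordinary Eisenstein spaces have dimension $\operatorname{rank}\mathcal E$. Their Hecke eigenvalues converge to those for $f$. After shrinking $\mathcal B$, these spaces are thus the fibres $\mathcal E_{a'}$ at integers $a'\geq a$. The extension $\mathcal M_{a'}$ is given by the classes $c(\Phi)$ in that weight.

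(1) Let $\mathcal E_0\subset\mathcal E$ be the saturated submodule on which inertia at $p$ acts by $\chi_{\rm cyc}^{-1}$. It has half the rank of $\mathcal E$, and its classical fibres are the sums of the lines $E_0$. Its preimage in $\mathcal M$ is de Rham at all integers $a'>a$ by Lemma \ref{lem:geom}, with Hodge--Tate weights independent of $a'$. The locus where a family is de Rham with weights in a fixed interval is Zariski closed \cite[Th\'eor\`eme B]{BC}. So this preimage is de Rham at $a$.

(2) The class of $\mathcal M$ lies in the finite $\cO(\mathcal B)$-module $H^1(\Gal_{\Q,S'},\mathcal E^\vee\otimes V_\pi)$, for a finite set $S'$. This module has no torsion at $a$, since $H^0(\Q,W)=0$. The class is non-zero at $a$, so it is not torsion. It is then non-zero in all but finitely many fibres.
\end{proof}

Part (4) of the Main Theorem follows from Proposition \ref{prop:family}(2), part (3) and Theorem \ref{thm:ES}.

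\section{Selmer groups}\label{sec:Sel}
Let $F_\infty$ be the compositum of $\Q(\mu_{p^\infty},p^{1/p^\infty})$ and the discriminant field of whichever of $V,V^+$ has even dimension. The hypotheses of Corollary \ref{cor:BK} are as follows.
\begin{itemize}
\item[(a)] $V_\pi$ is a sum of copies of a representation $\rho$ with geometric Frobenius eigenvalues $\ell^{n/2}\beta_j$. Among its Hodge jumps $-b,1,\dots,n-1,k$, the first and last are simple.
\item[(b)] There is a residual Galois representation $\bar\rho_\tau$ with geometric Frobenius eigenvalues $\ell^{d/2}y_j$.
\item[(c)] $W_0$ is absolutely irreducible on every open subgroup. No Euler factor of $L(W_0^\vee(1),z)$ at a finite prime has a pole at $z=0$.
\item[(d)] Some $g_0\in\Gal_{F_\infty}$ fixes exactly a line in $W_0$ and no non-zero vector in $\overline V_f\otimes(\overline V_f\oplus\bar\rho_\tau)$. It is a limit of elements of $\Gal_{F_\infty}$ fixing no non-zero vector in $W_0$.
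\end{itemize}

\begin{rmk}\label{rmk:hyp}
Hypotheses (a) and (b) are the expected descriptions of the Galois representations. For $\GSp_4$, (a) holds up to semisimplification for non-endoscopic $\pi$ by work of Taylor and Weissauer, and (b) is class field theory.

Under (b), $\cP$ is a Chebotarev set. Twist any $f$ by a character of prime order greater than $2n+1$, different from $p$, and ramified at a new prime. Then $\cP$ has positive density, since at most $2n+1$ values of the character are excluded.

Here is a situation where (d) holds. Suppose that $\rho$ and $V_f$ are defined over $\Q_p$, and that some $g\in\Gal_{F_\infty}$ has distinct eigenvalues on $\bar\rho$, all in $\mathbb F_p\setminus\{\pm1\}$. Suppose that the kernel of $\rho\oplus\bar\rho_\tau$ in $\Gal_{F_\infty}$ acts on $V_f$ through a group containing $\mathrm{SL}_2(\Z_p)$, with more than $2n+3$ determinants modulo $p$. As $\dim\rho>\dim\bar\rho_\tau$, some eigenvalue of $\rho(g)$ is not residually an eigenvalue of $\bar\rho_\tau(g)$. Adjust $g$ so that its inverse is an eigenvalue on $V_f$. The other eigenvalue on $V_f$ must then avoid at most $2n+3$ residue classes.
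\end{rmk}

\begin{proof}[Proof of Corollary \ref{cor:BK}]
We use Kolyvagin's argument with one auxiliary prime, as in \cite{Rub}. We give details because $\cP$ is restricted. Project the Euler system to $W_0$ so that (3), respectively (4), still holds, and let $T$ now be a lattice in $W_0$.

Let $y\in H^1_f(\Q,W_0^\vee(1))$. By (c), $y$ is locally trivial away from $p$, and $H^1_g(\Q_p,W_0)=H^1_f(\Q_p,W_0)$. Scale $y$ to be integral and integrally trivial at the bad primes other than $p$. We show that $y=0$.

\emph{The condition at $p$.} In case (4) put $H^1_+=H^1_f(\Q_p,W_0)$. In case (3) let $H^1_+$ consist of the classes with de Rham image in $H^1(\Q_p,\rho\otimes E_0^\vee)$. In this case $\exp^*$ embeds $H^1_+/H^1_f$ in the line $\Fil^0D_{\rm dR}(\rho\otimes(E/E_0)^\vee)$. So $H^1_+=H^1_f+Lc_1$ by Proposition \ref{prop:family}(1). Global reciprocity shows that $y$ is orthogonal to $c_1$ at $p$.

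Thus $y$ is orthogonal to $H^1_+$ in both cases. If $\chi(p)=1$, the $\chi$-component of $c_\ell$ lies in $H^1_+$ at $p$. This follows from Lemma \ref{lem:geom}, or from Proposition \ref{prop:family}(1) for $f\otimes\chi$.

\emph{The derivative class.} Choose cocycles for $c_1$ and $y$. Writing $\adj$ for the adjugate on $T$, put
\[\Theta(g)=\langle\adj(g-1)c_1(g),y(g)\rangle.\]
Let $\ell\in\cP$ and $g=\Fr_\ell$. Suppose that $p^N$ divides $P_\ell(1)$, that $p^NP_\ell(1)$ divides $\ell-1$, and that $p$ is a $p^N$-th power modulo $\ell$. We claim that $\Theta(g)\equiv0\bmod p^N$.

By Shapiro's lemma, represent $c_\ell$ by a cocycle $\tilde c$ in $T\otimes\cO[\Delta_\ell]$ with augmentation exactly $P_\ell(1)c_1$. Let a generator $\iota$ of tame inertia at $\ell$ act by $1+Z$. Then $\tilde c\equiv Z\kappa$ modulo $(p^N,Z^2)$, for a cocycle $\kappa$ in $T/p^N$.

The weight of $W_0$ is not $-2$, so $c_\ell$ is unramified at all good places of $\Q(\ell)$. Hence, locally at $\ell$, we can write $\tilde c=c'+\partial m$. Here $c'$ is trivial on inertia, and $c'(g)$ is the norm element times some $x\in T$. Let $\bar m$ be the augmentation of $m$. Then $\kappa(\iota)=\bar m$ and
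\[P_\ell(1)c_1(g)=|\Delta_\ell|x+(g-1)\bar m.\]
Since $P_\ell(1)=\det(1-g^{-1})$, we find that $\kappa(\iota)$ is a unit times $\adj(g-1)c_1(g)$ modulo $p^N$. The local pairing of $\kappa$ and $y$ at $\ell$ is therefore a unit times $\Theta(g)$.

The prime $p$ splits in the subfield of $\Q(\ell)$ of degree $p^N$. So at $p$ the class $\kappa$ lifts to an integral class in $H^1_+$, and its pairing with $y$ vanishes. At every other prime, either $y$ is trivial or both classes are unramified. Global reciprocity proves the claim.

\emph{Conclusion.} Let $g\in\Gal_{F_\infty}$ be close to $g_0$, with $\det(g-1)\neq0$. Approximating $g$ by Frobenius elements shows that $p^N\mid\Theta(g)$ whenever $p^N\mid\det(g-1)$. By (d), $\Theta(g_0)=0$.

Let $\mathcal G\subset\Gal_{F_\infty}$ be the subgroup acting trivially on $W_0$, $\overline V_f$ and $\bar\rho_\tau$. The same argument gives $\Theta(hg_0)=0$ for $h\in\mathcal G$. Replacing $h$ by its powers, we obtain
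\[\langle\adj(g_0-1)c_1(h),y(h)\rangle=0.\]
The adjugate has rank one. So the left side is a product of two homomorphisms $\mathcal G\to L$, and one of them vanishes. By irreducibility, $c_1$ or $y$ vanishes on $\mathcal G$.

Restriction to $\mathcal G$ is injective on $H^1$ for both representations. Indeed, they are strongly irreducible with determinant of infinite order, so their images contain scalars of infinite order and Sah's lemma applies. The Kummer extension in $F_\infty$ contributes nothing, as neither representation contains $\Q_p(1)$. Since $c_1\neq0$, we get $y=0$.

Finally, global duality gives
\[\dim H^1_f(\Q,W_0)=\dim D_{\rm dR}(W_0)/\Fil^0-\dim H^0(\mathbb R,W_0).\]
The last term is $\dim\rho$, since $V_f$ is odd. The Hodge jumps of $W_0$ are $j-k'$ and $j-1$, where $j$ runs through those of $\rho$. By (a), the difference is $0$ if $k'=k$ and $1$ if $k'>k$. In the latter case $c_1$ is a non-zero element of $H^1_f(\Q,W_0)$, so it is a generator.
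\end{proof}

\end{document}
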